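\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fro}{\mathfrak{o}}
\newcommand{\Frp}{\mathfrak{p}}
\newcommand{\Frq}{\mathfrak{q}}
\newcommand{\Frl}{\mathfrak{l}}
\newcommand{\Frh}{\mathfrak{h}}
\newcommand{\Frsl}{\mathfrak{sl}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\qf}[1]{\langle #1 \rangle}
\newcommand{\conj}[1]{\overline{#1}}
\newcommand{\Case}[1]{\smallskip\noindent\mbox{\bf Case #1}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

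\newtheorem{Rmk}{Remark}
\newtheorem{Lem}{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}

\title[Local-global principle for Hermitian lattices]
{The local-global principle for definite Hermitian lattices\\ in every positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A positive definite Hermitian lattice usually fails to represent some of the lattices that it
represents locally. We prove that, over any CM field, a lattice of rank $n$ primitively represents
every lattice of rank less than $n$ and of large minimum that it primitively represents locally. We
give an asymptotic formula for the number of these representations, and we trace every exception
to a sublattice of bounded discriminant.
\end{abstract}

\maketitle

\section{Introduction}

Congruences give the simplest necessary conditions for the solvability of a Diophantine equation.
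Much of the arithmetic of quadratic and Hermitian forms is an attempt to learn when they are
sufficient. For indefinite forms the matter is governed by strong approximation (see \cite{HL} for
the Hermitian case). For definite forms it is much harder.

Dickson \cite{Dickson} began the study of \emph{regular} quadratic forms, those for which the
congruences always suffice. Watson \cite{Watson} proved that the regular ternary forms are finite in
number up to similarity, and Jagy, Kaplansky and Schiemann \cite{JKS} reduced them to a list of
$913$. The Hermitian theory is parallel. Earnest and Khosravani \cite{EK2} proved a finiteness
theorem for binary normal regular lattices over imaginary quadratic fields, and B.~M.~Kim, J.~Y.~Kim
and Park \cite{KKP} found that there are exactly $68$ primitive ones.

Regularity is therefore rare. For a general lattice $L$ one asks instead whether the local conditions
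suffice to represent a lattice $M$ whose minimum is large. For quadratic lattices and $\rank M=1$
this goes back to Kloosterman \cite{Kloosterman} and Tartakowsky. Hsia, Kitaoka and Kneser
\cite{HKK} proved it for $\rank L\ge2\rank M+3$. For primitive representations, Ellenberg and
Venkatesh \cite{EV} reached codimension five, and Einsiedler, Lindenstrauss, Mohammadi and Wieser
\cite{ELMW} reached codimension three. Both works use unipotent dynamics in the stabilizer of $M$.
In codimension two the stabilizer is a torus and that method does not apply. There Duke and
Schulze-Pillot \cite{DSP} settled the case $\rank M=1$. Recently W.~Kim, Wieser and Yang \cite{KWY}
obtained a lower bound for the number of representations when $\rank M=2$, under splitting
conditions at two primes.

For Hermitian lattices, Hsia and Prieto-Cox \cite{HP} obtained results in the spirit of \cite{HKK}.
In codimension at least two the stabilizer of $M$ contains a nontrivial special unitary group, which
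falls within the scope of the general equidistribution theorem of \cite{ELMW}. The critical case is
codimension one, where the stabilizer is the torus $U(1)$. Its first instance is the representation
of integers by binary lattices, the subject of \cite{KKP}, and there one can pass to the associated
quaternary quadratic form. We know of no earlier local-global theorem for definite lattices in
codimension one with $\rank M\ge2$.

In this article we settle the critical case in all ranks. Let $E$ be an imaginary quadratic field,
or any CM field. Let $L$ and $M$ be positive definite Hermitian lattices over $E$ with
$\rank M<\rank L$. Write $m$ for the minimum of $M$, $d(L)$ for the discriminant of $L$, and $r(M,L)$
for the number of primitive representations. We prove in Theorem~\ref{Thm:main} that
\[
    r(M,L)=r(M,\gen L)\Bigl(1+O\bigl(d(L)^{C}\,m^{-c/\log\log 3m}\bigr)\Bigr),
\]
with constants depending only on $E$ and $\rank L$. So the local conditions guarantee a primitive
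representation once $m$ exceeds a bound almost polynomial in $d(L)$. No splitting condition is
imposed, nothing is assumed about the discriminant or the other successive minima of $M$, and no
unproved hypothesis is used. In Theorem~\ref{Thm:extension} we drop the condition on $m$ and show
that every failure of the local-global principle is caused by a sublattice of $M$ of bounded
discriminant.

In codimension one, the lattices of $\gen L$ containing $M$ are permuted by taking neighbors along
the line $M^\perp$. The main step is Proposition~\ref{Prop:lists}. It says that the reduction of this
line modulo a random prime cannot be confined to a short list, even when the list may depend on a
large amount of arbitrary information about the lattice. Because the information is arbitrary, the
statement can be proved by induction on the length of the list.

Several ideas are borrowed. The adelic formulation is that of \cite{EV}. The use of neighbors together
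with a spectral gap is Linnik's method, as presented in \cite{EMV}. The use of many primes to prevent
concentration follows Bourgain and Lindenstrauss \cite{BL} and Gallagher's larger sieve
\cite{Gallagher}. The inductive step rests on the method of Bourgain and Gamburd \cite{BG} and the
product theorem \cite{BGT}, \cite{PS}. Raising a dimension in small steps before applying a spectral
gap is a familiar plan in effective dynamics \cite{LM}, and unbalanced successive minima are treated
in stages, as in \cite{KWY}.

\section{Preliminaries}\label{sec:Preliminaries}

Let $E$ be a CM field with ring of integers $\Fro$ and maximal totally real subfield $F$. All
Hermitian spaces $(V,H)$ over $E$ are totally positive definite, and $H$ is linear in the first
variable. A lattice $L$ is a finitely generated $\Fro$-submodule of such a space with
$H(L,L)\subset\Fro$. It need not be free. A sublattice $M\subset L$ is \emph{primitive} if
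$M=L\cap EM$. A \emph{representation} is a linear map preserving $H$, and it is primitive if its image
is primitive. The same terms are used over the completions at the finite places of $F$, and
\emph{locally} means at all of these places.

We fix $E$ and an integer $n\ge2$, and all ranks are at most $n$. The positive constants $c$, $C$ and
those implied by $\ll$ depend only on $E$ and $n$. The values of $c$ and $C$ may change from line to
line.

The \emph{associated quadratic lattice} of $L$ is the $\Z$-module $L$ with the bilinear form
$\Tr_{E/\Q}H$. We write $|v|^2=\Tr_{E/\Q}H(v,v)$, and we denote the minimum and the determinant of
this quadratic lattice by $\min L$ and $d(L)$. We put $d(0)=1$. If $L\ne0$ and $p\nmid d(L)$, then $p$
is unramified in $E$ and $L$ is unimodular at $p$.

By Minkowski reduction, $L$ has a $\Z$-basis of vectors $b$ with $|b|^2\ll d(L)$. We call it a
\emph{reduced basis}. The coordinates of a vector $v$ in it are $\ll d(L)^C|v|$. The values of $H$ on
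a reduced basis determine $L$, so there are $\ll\Delta^C$ isometry classes with $d(L)\le\Delta$. Also
$|\Aut L|\ll1$, and for $B\ge1$ there are $\ll B^C$ vectors $v\in L$ with $|v|\le B$. For a primitive
sublattice $N\subset L$, let $N^\perp$ be its orthogonal complement in $L$. The projection of $L$ to
$EN$ lies in the $\Z$-dual of $N$, and hence
\begin{equation}\label{eq:perp}
    d(N)L\subset N\perp N^\perp,\qquad d(N^\perp)\le d(L)d(N).
\end{equation}

Let $V$ have dimension $n$, let $G=U(V)$, and let $\A$ be the ring of finite adeles of $F$. For a
lattice $\Lambda$ spanning $V$, its genus is $\gen\Lambda=G(\A)\Lambda$. We denote its stabilizer in
$G(\A)$ by $K(\Lambda)$. A \emph{lattice with level} is a triple $(\Lambda,K,\Delta)$, where $\Delta$
is a positive multiple of $d(\Lambda)$ and $K$ is a subgroup of $K(\Lambda)$ containing all elements
that act trivially on $\Lambda/\Delta\Lambda$. We put
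\[
    Y=G(F)\backslash G(\A)/K
\]
and give this finite set the probability measure $\nu$ coming from the Haar measure. The mass of the
class of $g$ is proportional to $|G(F)\cap gKg^{-1}|^{-1}$. So
\begin{equation}\label{eq:mass}
    |Y|\ll\Delta^C,\qquad \nu(y)\gg|Y|^{-1}\quad\text{for all }y\in Y.
\end{equation}

For a primitive sublattice $M\subset\Lambda$, let $G_M=U(EM^\perp)$ be its pointwise stabilizer. Let
$\mu_M$ be the image in $Y$ of the invariant probability measure on $G_M(F)\backslash G_M(\A)$. Our
task is to estimate
\[
    \|\mu_M-\nu\|=\sum_{y\in Y}|\mu_M(y)-\nu(y)|.
\]

If $N\subset\Lambda$ is primitive, then \eqref{eq:perp} shows that
\[
    \bigl(N^\perp,\ K\cap G_N(\A),\ \Delta_N\bigr),\qquad
    \Delta_N=\Delta\,d(N)\,d(N^\perp)\le(\Delta\,d(N))^2,
\]
is again a lattice with level. We call it the \emph{restriction} to $N^\perp$. The natural map from
its set of classes $Y_N$ to $Y$ sends the Haar measure to $\mu_N$. For a primitive $M\supset N$, it
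sends $\mu_{M\cap N^\perp}$ to $\mu_M$. It does not increase the distance between two measures.

Let $\Frp$ be a prime ideal of $\Fro$ whose norm is a rational prime $p\nmid\Delta$, and let $w$ be
the place of $F$ below it. Then $\Frp\ne\conj\Frp$ and $G(F_w)=\GL(V_\Frp)\cong\GL_n(\Q_p)$. The form
$H$ puts $\Lambda/\Frp\Lambda$ and $\Lambda/\conj\Frp\Lambda$ in duality. Let $\ell$ be a line in
$\Lambda/\Frp\Lambda$, spanned by the class of $e\in\Lambda$. The \emph{neighbor} $\Lambda(\ell)$ is
given by
\[
    \Lambda(\ell)_\Frp=\Lambda_\Frp+p^{-1}\Z_p\,e,\qquad
    \Lambda(\ell)_{\conj\Frp}=\{u\in\Lambda_{\conj\Frp}\mid H(u,e)\equiv0\ (\mathrm{mod}\ \conj\Frp)\},
\]
and it agrees with $\Lambda$ at all other primes. More generally, for $g\in G(\A)$ and a line $\ell$
in $g\Lambda/\Frp g\Lambda$, the \emph{neighbor of $gK$ along $\ell$} is the unique coset $g'K$ with
$g'\in gG(F_w)$ and $g'\Lambda=(g\Lambda)(\ell)$. Averaging over all $\ell$ defines the Hecke operator
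$T_\Frp$ on $L^2(Y,\nu)$.

The determinant maps $Y$ onto the finite group $U(1)(F)\backslash U(1)(\A)/\det K$, and its fibers
have equal mass. Let $\Pi$ be the operator that averages a function over these fibers.

\begin{Lem}\label{Lem:gap}
If $\Pi f=0$, then $\Pi T_\Frp f=0$ and $\|T_\Frp f\|_2\le2p^{-1/4}\|f\|_2$.
\end{Lem}

\begin{proof}
Let $\mathcal H$ be the orthogonal complement in $L^2(G(F)\backslash G(\A))$ of the functions of
$\det g$. It is invariant under $G(\A)$, and its $K$-fixed vectors are the functions $f$ with
$\Pi f=0$. The operator $T_\Frp$ is the action of $t=\diag(p^{-1},1,\dots,1)$ followed by averaging
over $\GL_n(\Z_p)$. By strong approximation for $SU(V)$ \cite[Theorem 7.12]{PR}, $\mathcal H$ has no
nonzero vector fixed by $\SL_n(\Q_p)$.

For $n\ge3$, Oh's theorem \cite[Theorem 1.1]{Oh} applies to any unitary representation with this
property. It bounds the matrix coefficient of $t$ between $\GL_n(\Z_p)$-fixed unit vectors by
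$2\sqrt p/(p+1)$.

For $n=2$, the group $SU(V)$ is the norm one group of a quaternion algebra over $F$. By the
Jacquet--Langlands correspondence \cite{JL}, the unramified components of $\mathcal H$ at $w$ are
unitary twists of local components of cuspidal representations of $\GL_2$ over $F$. Their Satake
parameters have absolute value at most $p^{1/4}$ by \cite{GJ}. So the eigenvalues of $T_\Frp$ have
absolute value at most $2p^{3/4}/(p+1)$.
\end{proof}

\section{Expansion in projective spaces}\label{sec:Expansion}

This section contains three lemmas on matrices. Put $s=(n^2-1)^2$. We call a tuple $(g_0,\dots,g_s)$
of invertible $n\times n$ matrices over a field \emph{degenerate} if the operators
$\Ad(g_0^{-1}g_a)$, $0\le a\le s$, generate a proper subalgebra of
$\operatorname{End}(\Frsl_n)$. The algebra they generate is spanned by the words of length at most
$s$. So degeneracy means the vanishing of a fixed finite family of determinants, which are integral
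polynomials in the entries of the $g_a^{\pm1}$.

The first lemma is an application of the method of \cite{BG}. For $n=2$ it is essentially a theorem
of Bourgain \cite{Bourgain}. We use two results on the group $\Gamma=\operatorname{PSL}_n(\F_p)$,
$p\ge5$. Here $\|\omega\|_2^2=\sum_g\omega(g)^2$.
\begin{enumerate}
\item[(a)] (Weighted Balog--Szemer\'edi--Gowers lemma \cite[Chapter 4]{Tao}.) Let $\omega$ be a
symmetric probability measure on $\Gamma$ with $\|\omega*\omega\|_2\ge\|\omega\|_2/R$, where $R\ge2$.
Then there are a symmetric set $S$ and an element $g$ with $|S^3|\le R^C|S|$,
$R^{-C}\le|S|\,\|\omega\|_2^2\le R^C$ and $\omega(gS)\ge R^{-C}$.
\item[(b)] (Product theorem \cite{PS}; see also \cite{BGT}.) If $S$ generates $\Gamma$, then
$S^3=\Gamma$ or $|S^3|\gg|S|^{1+c}$.
\end{enumerate}
We also recall that a nontrivial complex representation of $\Gamma$ has dimension at least $(p-1)/2$.

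\begin{Lem}\label{Lem:BG}
There is $\epsilon>0$, depending only on $n$, such that the following holds for all large primes $p$.
Let $0<B\le p^{\,n-1-1/20}$, and let $A,A'\subset\PP^{n-1}(\F_p)$ have at most $B$ elements each. Let
$\omega$ be a probability measure on $\GL_n(\F_p)$ such that $|gA\cap A'|>p^{-\epsilon}B$ for all $g$
in its support. Then $s+1$ independent samples from $\omega$ are degenerate with probability at least
$p^{-1/8}$.
\end{Lem}

\begin{proof}
Only the images in $\operatorname{PGL}_n(\F_p)$ matter. Some coset of $\Gamma$ has mass at least
$1/n$. We condition on it and translate on the left, changing $A'$ accordingly. This lets us assume
that $\omega$ is a measure on $\Gamma$, at the cost of a constant factor in the probability. Put
$\tau=1/(16(s+1))$. We claim that, if $\epsilon$ is small, then $\omega(g\Sigma)\ge p^{-\tau}$ for
some $g$ and some proper subgroup $\Sigma$.

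Suppose not. Let $\omega_0$ be the law of $g^{-1}g'$ for independent samples $g,g'$, and put
$\omega_{r+1}=\omega_r*\omega_r$. Each $\omega_r$ is symmetric and gives mass less than $p^{-\tau}$ to
every left coset of a proper subgroup. In particular $\|\omega_r\|_2^2\le p^{-\tau}$. Take
$R=p^\theta$ with $\theta>0$ small in terms of $n$. Since $p^{-n^2}\le\|\omega_r\|_2\le1$, there is
$r\le n^2/\theta$ with $\|\omega_{r+1}\|_2\ge\|\omega_r\|_2/R$.

The set $S$ given by (a) generates $\Gamma$, because $\omega_r(gS)>p^{-\tau}$. It also satisfies
$|S|\ge p^{\tau/2}$. So (b) forces $S^3=\Gamma$, and therefore
$|\Gamma|\,\|\omega_r\|_2^2\le R^{2C}\le p^{1/2}$. For a nontrivial irreducible representation $\pi$,
the Plancherel formula now gives
\[
    \|\pi(\omega)\|^{2^{r+2}}=\|\pi(\omega_r)\|^2\le\frac{2p^{1/2}}{p-1}
\]
in operator norm. Thus $\|\pi(\omega)\|\le p^{-\epsilon_0}$, where $\epsilon_0>0$ depends only on $n$.
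Since $\Gamma$ is transitive on $\PP^{n-1}(\F_p)$, we get
\[
    p^{-\epsilon}B<\sum_g\omega(g)\,|gA\cap A'|\le\frac{|A||A'|}{p^{n-1}}+p^{-\epsilon_0}B
    \le(p^{-1/20}+p^{-\epsilon_0})B.
\]
This is false for large $p$ if $\epsilon<\min(1/20,\epsilon_0)$. The claim follows.

Next we show that $\Sigma$ has a subgroup $\Sigma_0$ of index $\ll1$ such that $\Ad\Sigma_0$ generates
a proper subalgebra. Let $\widetilde\Sigma$ be the preimage of $\Sigma$ in $\SL_n(\F_p)$. If
$p\nmid|\widetilde\Sigma|$, then $\widetilde\Sigma$ lifts to characteristic zero. Jordan's theorem
gives an abelian $\Sigma_0$, which is enough.

If $p$ divides $|\widetilde\Sigma|$, we argue as in \cite{Nori}. The logarithms of the elements of
order $p$ span a nonzero subspace of $\Frsl_n(\F_p)$ invariant under $\Ad\Sigma$. If it is proper, we
take $\Sigma_0=\Sigma$. Otherwise some elements $u_1,\dots,u_{n^2-1}$ of order $p$ have independent
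logarithms. The map $(t_a)\mapsto\prod_a\exp(t_a\log u_a)$ sends $\F_p^{\,n^2-1}$ into
$\widetilde\Sigma$. It is polynomial of bounded degree, and its differential is injective at the
origin. Hence the differential is injective at half of the points at least. Such points are isolated
in their fibers, and by B\'ezout's theorem a fiber has $\ll1$ isolated points. So
$|\widetilde\Sigma|\gg p^{n^2-1}$, and $\Sigma$ has index $\ll1$ in $\Gamma$. For large $p$ this
contradicts the lower bound for the dimension of a representation.

Some left coset of $\Sigma_0$ has mass $\gg p^{-\tau}$, and every tuple in it is degenerate. So the
probability in question is $\gg p^{-\tau(s+1)}=p^{-1/16}$.
\end{proof}

\begin{Lem}\label{Lem:Burnside}
Let $\omega$ be a finitely supported probability measure on $\GL_n(E)$, and let $E^a$ be an algebraic
closure of $E$. Suppose that $\omega\{g\mid g\Frh g^{-1}=\Frh'\}\le\theta$ for all nonzero proper
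subspaces $\Frh,\Frh'$ of $\Frsl_n(E^a)$. Then $s+1$ independent samples from $\omega$ are degenerate
with probability at most $s\theta$.
\end{Lem}

\begin{proof}
Let $\mathcal A_a$ be the $E^a$-algebra generated by the $\Ad(g_0^{-1}g_b)$ with $b\le a$. For a
degenerate tuple, the $s+1$ algebras $\mathcal A_a$ have dimensions less than $s$. So
$\mathcal A_a=\mathcal A_{a-1}$ for some $a$ with $1\le a\le s$, and this algebra is proper. By
Burnside's theorem it preserves a nonzero proper subspace $\Frh$, which we may choose as a function
of $g_0,\dots,g_{a-1}$. Then $g_a\Frh g_a^{-1}=g_0\Frh g_0^{-1}$. For each $a$, this has probability
at most $\theta$.
\end{proof}

The next lemma will reduce the hypothesis of Lemma~\ref{Lem:Burnside} to a statement about
hyperplanes.

\begin{Lem}\label{Lem:local}
Let $p>n$, let $E'$ be a finite extension of $\Q_p$, and let $\Frh,\Frh'$ be nonzero proper subspaces
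of $\Frsl_n(E')$. There are $2n$ hyperplanes in $\F_p^n$ and $n$ hyperplanes in its dual with the
following property. Suppose that $\gamma\in M_n(\Z_p)$ satisfies $\det\gamma\in p\Z_p^\times$ and
$\gamma\Frh\gamma^{-1}=\Frh'$. Then either the kernel of $\gamma\bmod p$ lies in one of the former
hyperplanes, or the annihilator of the image of $\gamma\bmod p$ lies in one of the latter.
\end{Lem}

\begin{proof}
It is enough to find hyperplanes over the residue field of $E'$, since each of them meets $\F_p^n$,
or its dual, in a proper subspace. Let $\Frh_0$ and $\Frh_0'$ be the reductions of the modules of
integral matrices in $\Frh$ and $\Frh'$. They are nonzero proper subspaces of $\Frsl_n$ over the
residue field. Choose a nonzero $S\in\Frh_0$, and a nonzero $S^*\in\Frsl_n$ orthogonal to $\Frh_0$ for
the trace form. Neither is scalar, as $p>n$. So the eigenvectors of $S$ and of $S^*$ are covered by
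$2n$ hyperplanes. These form the first family.

Let $\Phi$ be the set of linear forms $\phi$ such that $v\otimes\phi\in\Frh_0'$ for some $v\ne0$. If
$\Phi$ does not span the dual space, the second family is one hyperplane containing $\Phi$. Otherwise
we choose a basis $\phi_1,\dots,\phi_n$ in $\Phi$, with corresponding vectors $v_1,\dots,v_n$. The
second family then consists of the hyperplanes $\{\phi\mid\phi(v_a)=0\}$.

Given $\gamma$, choose $\Z_p$-bases of the source and of the target in which
$\gamma=\diag(p,1,\dots,1)$. Modulo $p$, the first basis vector $e$ of the source spans the kernel,
and the first coordinate $\psi$ of the target spans the annihilator of the image. Suppose that $e$ is
an eigenvector of neither $S$ nor $S^*$. Lift $S$ to an integral matrix $\widetilde S\in\Frh$. Then
$p\gamma\widetilde S\gamma^{-1}\in\Frh'$ is integral. It reduces to $v\otimes\psi$ with
$v=(0,S_{21},\dots,S_{n1})\ne0$. So $\psi\in\Phi$, and we are done unless $\Phi$ spans.

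Suppose that $\Phi$ spans and that $\psi(v_a)\ne0$ for all $a$. Since
$\psi\circ(v_a\otimes\phi_a)=\psi(v_a)\phi_a$, every row vector is the first row of an element of
$\Frh_0'$. For $b\ne1$, take an element whose first row is the $b$-th unit vector, and lift it to an
integral matrix $S'\in\Frh'$. Then $p\gamma^{-1}S'\gamma\in\Frh$ is integral, and it reduces to the
matrix unit in position $(1,b)$. By orthogonality $S^*_{b1}=0$ for all $b\ne1$. So $e$ is an
eigenvector of $S^*$, which is a contradiction.
\end{proof}

\section{Lattices containing a given sublattice of corank one}\label{sec:Corank}

Throughout this section $(\Lambda,K,\Delta)$ is a lattice with level of rank $n$, and
$M\subset\Lambda$ is a primitive sublattice of rank $n-1$. We put $m=\min M$ and assume that
\begin{equation}\label{eq:standing}
    \log d(M)\le(\log m)^2,\qquad \Delta\le m^{1/\log\log m},
\end{equation}
and that $m$ is sufficiently large in terms of $E$ and $n$. We write $A\lesssim B$ for
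$A\ll(\Delta\log m)^CB$. For any fixed $\theta>0$, this implies $A\le m^\theta B$ when $m$ is large.

For $(\log m)^3\le Q\le m$, let $\cP(Q)$ be the set of prime ideals $\Frp$ of $\Fro$ whose norm is a
rational prime $p\in[Q,2Q]$ not dividing $\Delta\,d(M)$. It is closed under conjugation. The prime
ideal theorem and \eqref{eq:standing} give $Q/\log Q\ll|\cP(Q)|\ll Q$.

The group $G_M\cong U(1)$ is commutative, so
\[
    \Omega=G_M(F)\backslash G_M(\A)/(K\cap G_M(\A))
\]
is a finite abelian group. The measure $\mu_M$ is the image of the uniform measure on $\Omega$. Random
elements of $\Omega$ and of $\cP(Q)$ are always uniform and independent.

Let $L_1,\dots,L_h$ represent the classes of $\gen\Lambda$, so that $h\lesssim1$. From a reduced basis
of each $L_i$ we extract an $E$-basis of $V$, which we call \emph{the basis of $L_i$}. Its $\Fro$-span
has index $\lesssim1$ in $L_i$, so it is a local basis of $L_i$ at all rational primes exceeding this
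index.

For each $x\in\Omega$, fix a representative $t_x\in G_M(\A)$ and an element $\delta_x\in G(F)$ with
$\delta_xt_x\Lambda=L_{i(x)}$ for some index $i(x)$. Then $M(x)=\delta_xM$ is a primitive sublattice
of $L_{i(x)}$ isometric to $M$. Let $e(x)$ be a shortest nonzero vector of $M(x)^\perp$. By
\eqref{eq:perp} and \eqref{eq:standing},
\begin{equation}\label{eq:height}
    \log|e(x)|\lesssim1.
\end{equation}
Let $\ell_\Frp(x)$ be the image of $M(x)^\perp$ in $L_{i(x)}/\Frp L_{i(x)}$. It is a line.

For $\Frp\in\cP(Q)$, let $t_\Frp\in G_M(\A)$ act on $EM^\perp$ by $p^{-1}$ at $\Frp$, by $p$ at
$\conj\Frp$, and trivially elsewhere. Thus $t_{\conj\Frp}=t_\Frp^{-1}$, and $x\mapsto xt_\Frp$
preserves the uniform measure on $\Omega$. Since $M$ is unimodular at $p$, it splits $t_x\Lambda$
there. Hence $t_\Frp t_x\Lambda$ is the neighbor of $t_x\Lambda$ along the orthogonal complement of
$M$.

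Choose $\tau\in G_M(F)$ with $t_xt_\Frp\in\tau\,t_{xt_\Frp}K$, and put
$\gamma_\Frp(x)=\delta_{xt_\Frp}\tau^{-1}\delta_x^{-1}\in G(F)$. With $\gamma=\gamma_\Frp(x)$, $i=i(x)$
and $j=i(xt_\Frp)$, we have
\begin{equation}\label{eq:gamma}
    \gamma M(x)=M(xt_\Frp),\qquad \gamma^{-1}L_j=L_i(\ell_\Frp(x)),\qquad
    \gamma L_i=L_j(\ell_{\conj\Frp}(xt_\Frp)).
\end{equation}
In particular $p\gamma L_i\subset L_j$ and $p\gamma^{-1}L_j\subset L_i$. By the second equation,
$\gamma_\Frp(x)$ takes $\lesssim p^{n-1}$ values as $x$ varies.

\begin{Lem}\label{Lem:returns}
There is $a_0>0$ such that the following holds for $Q\le m^{a_0}$. Given $x\in\Omega$, an index $j$
and nonzero vectors $v,v'\in V$, there are $\lesssim1$ primes $\Frp\in\cP(Q)$ with $i(xt_\Frp)=j$ and
$\gamma_\Frp(x)v=v'$.
\end{Lem}

\begin{proof}
Let $\cQ$ be the set of these primes, and fix $\Frp_0\in\cQ$ of norm $p_0$. Put $i=i(x)$ and
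$\gamma_\Frp=\gamma_\Frp(x)$. For $\Frp\in\cQ$, the map $pp_0(\gamma_\Frp-\gamma_{\Frp_0})$ sends
$L_i$ into $L_j$. In reduced bases it is an integer matrix with entries $\lesssim Q^2$. All these maps
annihilate $v$. By Cramer's rule they annihilate a nonzero $u_0\in L_i$ with $|u_0|\lesssim Q^C$.

Put $u=p_0u_0$. If $a_0$ is small, then $|u|^2<m$. So $u\notin M(x)$, that is, $H(u,e(x))\ne0$. For
every $\Frp\in\cQ$ we have $\gamma_\Frp u=\gamma_{\Frp_0}u\in L_j$. By \eqref{eq:gamma} this gives
$u\in L_i(\ell_\Frp(x))$, and hence $H(u,e(x))\in\conj\Frp$. By \eqref{eq:height}, the nonzero integer
$H(u,e(x))$ has $\lesssim1$ prime divisors.
\end{proof}

\begin{Lem}\label{Lem:hyperplane}
There is $a>0$ such that, for every index $i$ and every hyperplane $W\subset V$,
\[
    \Pr[\,i(x)=i,\ e(x)\in W\,]\le m^{-a}.
\]
\end{Lem}

\begin{proof}
For $1\le k\le n$, let $\beta_k$ be the maximum of $\Pr[\,i(x)=i,\ U\subset EM(x)\,]$ over all $i$ and
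all subspaces $U\subset V$ of dimension $k$. Then $\beta_n=0$, and we have to bound $\beta_1$.

Let $k<n$, and let $i$ and $U$ attain $\beta_k$. Let $Q\le m^{a_0}$. For $x\in\Omega$ put
\[
    \cQ(x)=\{\Frp\in\cP(Q)\mid i(xt_\Frp)=i,\ U\subset EM(xt_\Frp)\}.
\]
The mean of $|\cQ(x)|$ is $\beta_k|\cP(Q)|$. For $\Frp\in\cQ(x)$, the subspace
$U_\Frp=\gamma_\Frp(x)^{-1}U$ lies in $EM(x)$. By \eqref{eq:gamma} and primitivity, $\gamma_\Frp(x)$
maps $L_{i(x)}\cap U_\Frp$ isometrically onto $L_i\cap U$.

Suppose that all the $U_\Frp$ coincide. Then there are $\ll1$ possibilities for the restriction of
$\gamma_\Frp(x)$ to this subspace. So $|\cQ(x)|\lesssim1$ by Lemma~\ref{Lem:returns}.

Otherwise $EM(x)$ contains a sum $U_\Frp+U_{\Frp'}$ of dimension greater than $k$. As $x$ and $\Frp$
vary, $\gamma_\Frp(x)$ takes $\lesssim Q^n$ values, so there are $\lesssim Q^{2n}$ such sums. Hence
this case has probability $\lesssim Q^{2n}\beta_{k+1}$. Together the two cases give
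\[
    \beta_k\lesssim Q^{-1}+Q^{2n}\beta_{k+1}.
\]
If $\beta_{k+1}\le m^{-a'}$ with $0<a'\le a_0$, we take $Q=m^{a'/(3n)}$ and obtain
$\beta_k\le m^{-a'/(6n)}$. The lemma follows by descending induction on $k$.
\end{proof}

We may assume $a\le1$. For $\Frq\in\cP(Q)$, let $\rho(\Frq)$ be the maximum of
$\Pr[\,i(x)=i,\ \ell_\Frq(x)\subset W\,]$ over all $i$ and all hyperplanes $W\subset L_i/\Frq L_i$.

\begin{Lem}\label{Lem:sieve}
Fix $0<\theta\le a$ and let $Q=m^\theta$. The proportion of $\Frq\in\cP(Q)$ with
$\rho(\Frq)>Q^{-1/(4n)}$ is at most $Q^{-1/4}$.
\end{Lem}

\begin{proof}
Take random $x_1,\dots,x_n\in\Omega$. When they have the same index $i$, let $D$ be the determinant of
$e(x_1),\dots,e(x_n)$ in the basis of $L_i$. For each $\Frq$, the probability that the indices agree
and $D\equiv0\pmod\Frq$ is at least $\rho(\Frq)^n$. By Lemma~\ref{Lem:hyperplane}, the probability that
the indices agree and $D=0$ is at most $nm^{-a}$. By \eqref{eq:height}, a nonzero $D$ vanishes modulo
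$\lesssim1$ primes. So the mean of $\rho(\Frq)^n$ is $\lesssim m^{-a}+|\cP(Q)|^{-1}$, and hence at most
$Q^{-1/2}$. Now apply Markov's inequality.
\end{proof}

\begin{Lem}\label{Lem:escape}
Let $\Frq_1,\Frq_2\in\cP(Q)$ have different norms. For $y\in\Omega$ put
\begin{equation}\label{eq:pair}
    x=yt_{\Frq_1},\qquad x'=yt_{\Frq_2},\qquad \gamma=\gamma_{\Frq_2}(y)\,\gamma_{\Frq_1}(y)^{-1}.
\end{equation}
Then for all $i,j$ and all nonzero proper subspaces $\Frh,\Frh'$ of $\Frsl(V\otimes_EE^a)$,
\[
    \Pr[\,i(x)=i,\ i(x')=j,\ \gamma\Frh\gamma^{-1}=\Frh'\,]\le2n\rho(\Frq_2)+n\rho(\conj\Frq_2).
\]
\end{Lem}

\begin{proof}
We complete at $\Frq_2$. There $\gamma_{\Frq_1}(y)$ is an isomorphism from $L_{i(y)}$ to $L_i$, and it
takes $\ell_{\Frq_2}(y)$ to $\ell_{\Frq_2}(x)$. So \eqref{eq:gamma} shows that $\gamma$ maps
$(L_i)_{\Frq_2}$ onto a submodule of prime index in $(L_j)_{\Frq_2}$. Modulo $\Frq_2$, its kernel is
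$\ell_{\Frq_2}(x)$ and the annihilator of its image is $\ell_{\conj\Frq_2}(x')$. Both $x$ and $x'$ are
uniformly distributed, so the assertion follows from Lemma~\ref{Lem:local}.
\end{proof}

We now come to the main step.

\begin{Prop}\label{Prop:lists}
There are $b,\kappa,C_0>0$, depending only on $E$ and $n$, with the following property. Let
$(\Delta\log m)^{C_0}\le X\le m^{1/\log\log m}$. Let $Z$ be any function on $\Omega$ with at most
$m^b$ values such that $Z(x)$ determines $i(x)$. For each $\Frp\in\cP(X)$ and each value $z$, with
corresponding index $i$, let $A_\Frp(z)$ be a set of at most $X^{n-1-1/20}$ lines in $L_i/\Frp L_i$.
Then, for random $x\in\Omega$ and $\Frp\in\cP(X)$,
\[
    \Pr[\,\ell_\Frp(x)\in A_\Frp(Z(x))\,]\le X^{-\kappa}.
\]
\end{Prop}

\begin{proof}
Choose $C_0\ge10$ so large that the bases of the $L_i$ are local bases at all primes $p\ge X$. Let
$P(\alpha)$ be the assertion that the proposition holds, with some $b,\kappa>0$, for sets of at most
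$X^\alpha$ lines. It is true for $\alpha<0$, since the sets are then empty. Let $\epsilon$ be as in
Lemma~\ref{Lem:BG}. It suffices to show that $P(\alpha-\epsilon)$ implies $P(\alpha)$ for
$0\le\alpha\le n-1-1/20$.

Suppose that $P(\alpha-\epsilon)$ holds with $b$ and $\kappa$. Put
\[
    \theta=\min\Bigl(a,\frac b{4n}\Bigr),\qquad Q=m^\theta,\qquad b'=\frac\theta{16n},\qquad
    \sigma=\frac1{8(s+1)}.
\]
Let $Z$ have at most $m^{b'}$ values, and let $|A_\Frp(z)|\le X^\alpha$. Put
$S_\Frp=\{x\mid\ell_\Frp(x)\in A_\Frp(Z(x))\}$, and let $\eta=\Pr[x\in S_\Frp]$ be the probability to
be bounded.

Take random $y\in\Omega$, $\Frp\in\cP(X)$ and $\Frq_1,\Frq_2\in\cP(Q)$. By the Cauchy--Schwarz
inequality, both $yt_{\Frq_1}$ and $yt_{\Frq_2}$ lie in $S_\Frp$ with probability at least $\eta^2$.
By Lemma~\ref{Lem:sieve}, all but a proportion $1/X$ of the pairs $(\Frq_1,\Frq_2)$ have different
norms and satisfy $\rho(\Frq_2),\rho(\conj\Frq_2)\le Q^{-1/(4n)}$. So we can fix such a pair for which,
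in the notation \eqref{eq:pair},
\begin{equation}\label{eq:CS}
    \Pr[\,x\in S_\Frp,\ x'\in S_\Frp\,]\ge\eta^2-X^{-1}.
\end{equation}

Put $z=Z(x)$ and $z'=Z(x')$. Since $2X<Q$, the map $\gamma$ induces an isomorphism
$L_{i(x)}/\Frp L_{i(x)}\to L_{i(x')}/\Frp L_{i(x')}$, and it takes $\ell_\Frp(x)$ to $\ell_\Frp(x')$. On
the event in \eqref{eq:CS}, the line $\ell_\Frp(x)$ therefore lies in
\[
    A^\sharp_\Frp(z,z',\gamma)=A_\Frp(z)\cap\gamma^{-1}A_\Frp(z').
\]
The triple $(z,z',\gamma)$ is a function of $x$. It has $\lesssim m^{2b'}Q^{2n-2}$ values, and so at
most $m^b$ values. We apply $P(\alpha-\epsilon)$ to this function and to those sets $A^\sharp_\Frp$
that have at most $X^{\alpha-\epsilon}$ elements. This gives
\begin{equation}\label{eq:split}
    \eta^2\le X^{-1}+X^{-\kappa}+\Pr\bigl[\,|A^\sharp_\Frp(z,z',\gamma)|>X^{\alpha-\epsilon}\,\bigr].
\end{equation}

It remains to bound the last term. The values of $(z,z')$ of probability less than $m^{-2b'}X^{-1}$
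have total probability at most $X^{-1}$. Fix any other value. It determines $i=i(x)$ and $j=i(x')$.
Let $\omega$ be the conditional law of the matrix of $\gamma$ in the bases of $L_i$ and $L_j$. This law
does not depend on $\Frp$. By Lemma~\ref{Lem:escape},
\[
    \omega\{g\mid g\Frh g^{-1}=\Frh'\}\le3n\,Q^{-1/(4n)}\,m^{2b'}X\le X^{-1}
\]
for all nonzero proper $\Frh,\Frh'$. By Lemma~\ref{Lem:Burnside}, $s+1$ independent samples from
$\omega$ are degenerate over $E$ with probability at most $s/X$.

The entries of $\gamma^{\pm1}$ have a common denominator $\lesssim Q^2$ that is prime to every
$\Frp\in\cP(X)$, and all their conjugates are $\lesssim1$. So for a nondegenerate tuple, one of the
determinants that test degeneracy is nonzero and has a numerator of norm at most $m^C$. Such a tuple
becomes degenerate modulo $\ll\log m$ primes of $\cP(X)$. Hence, for a random tuple and a random
$\Frp$,
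\begin{equation}\label{eq:degenerate}
    \Pr[\,\text{the tuple is degenerate modulo }\Frp\,]
    \le\frac sX+\frac{C\log m}{|\cP(X)|}\le X^{-1/2}.
\end{equation}

Let $u(\Frp)$ be the $\omega$-measure of the set of $\gamma$ with
$|A^\sharp_\Frp(z,z',\gamma)|>X^{\alpha-\epsilon}$. Suppose that $u(\Frp)\ge X^{-\sigma}$. We condition
$\omega$ on this set, reduce modulo $\Frp$, and apply Lemma~\ref{Lem:BG} with $B=X^\alpha$. It follows
that a random tuple is degenerate modulo $\Frp$ with probability at least
$X^{-\sigma(s+1)}p^{-1/8}\ge\frac12X^{-1/4}$. By \eqref{eq:degenerate}, the proportion of such $\Frp$
is at most $2X^{-1/4}$. So the mean of $u(\Frp)$ is at most $3X^{-\sigma}$.

Now \eqref{eq:split} gives $\eta^2\le2X^{-1}+X^{-\kappa}+3X^{-\sigma}$. Therefore $P(\alpha)$ holds
with $b'$ and $\kappa'=\frac13\min(\kappa,\sigma)$.
\end{proof}

\section{Equidistribution in the genus}\label{sec:Equidistribution}

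We first treat corank one, under the first condition of \eqref{eq:standing}. Then we remove both
restrictions.

\begin{Prop}\label{Prop:balanced}
Let $(\Lambda,K,\Delta)$ be a lattice with level of rank $n$. Let $M\subset\Lambda$ be primitive of
rank $n-1$ and minimum $m$, with $\log d(M)\le(\log m)^2$. Then
\[
    \|\mu_M-\nu\|\ll\Delta^C\,m^{-c/\log\log3m}.
\]
\end{Prop}

\begin{proof}
We may assume that $m$ is large, and that $b\le1$ and $\kappa\le1/16$ in Proposition~\ref{Prop:lists}.
Put
\[
    J=\Bigl\lfloor\frac{b\log m}{5n\log\log m}\Bigr\rfloor,\qquad X=(3/2)^J.
\]
Let $C_1\ge C_0$ be a large constant. If $X<(\Delta\log m)^{C_1}$, then $X\le\Delta^{2C_1}$ and the
assertion is trivial. So we assume $X\ge(\Delta\log m)^{C_1}$. Then \eqref{eq:standing} holds,
Proposition~\ref{Prop:lists} applies to $X$, and $|Y|\le X^{1/4}$.

Choose $\Frl_1,\dots,\Frl_J\in\cP((\log m)^3)$ with distinct norms. Let $K'$ be the subgroup of $K$
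that fixes the image of $M^\perp$ in $\Lambda/\Frl_j\Lambda$, as a line, for each $j$. Then
\[
    [K:K']\le(2\log^3m)^{nJ}\le m^{4b/5},\qquad \det K'=\det K,\qquad
    K'\cap G_M(\A)=K\cap G_M(\A).
\]
Define $Y'$, $\nu'$ and $\mu'$ like $Y$, $\nu$ and $\mu_M$, with $K'$ in place of $K$. Every point of
$Y'$ has $\nu'$-mass at least $1/m$. The determinant has at most $|Y|\le X^{1/4}$ fibers on $Y'$.
Lemma~\ref{Lem:gap} applies on $Y'$ to all $\Frp\in\cP(X)$. We claim that, for $S\subset Y'$,
\begin{equation}\label{eq:smallsets}
    \nu'(S)\le X^{-1/2}\quad\Longrightarrow\quad\mu'(S)\ll X^{-\kappa}\log m.
\end{equation}

Let $T$ be the mean of the $T_\Frp$ over $\Frp\in\cP(X)$, and put
$S_1=\{y\in Y'\mid T1_S(y)>X^{-1/8}\}$. We have $0\le\Pi1_S\le X^{1/4}\nu'(S)\le X^{-1/4}$. So
$T(1_S-\Pi1_S)\ge\frac12X^{-1/8}$ on $S_1$, and Lemma~\ref{Lem:gap} gives
\[
    \nu'(S_1)\le4X^{1/4}\cdot4X^{-1/2}\,\nu'(S)\le\tfrac12\nu'(S).
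\]

Put $Z(x)=\delta_xt_xK'\in G(\A)/K'$. This determines $i(x)$ and takes at most
$h\,[K(\Lambda):K']\le m^b$ values. Let $A_\Frp(z)$ be the set of lines along which the neighbor of $z$
has its class in $S$. The image of $xt_\Frp$ in $Y'$ is the class of the neighbor of $Z(x)$ along
$\ell_\Frp(x)$. Since $xt_\Frp$ is uniformly distributed,
\[
    \mu'(S)=\Pr[\,\ell_\Frp(x)\in A_\Frp(Z(x))\,].
\]
If the class of $z$ is not in $S_1$, then $T_\Frp1_S(z)\le X^{-1/16}$ for all but a proportion
$X^{-1/16}$ of the primes $\Frp$. When this inequality holds,
\[
    |A_\Frp(z)|\le X^{-1/16}\,|\PP^{n-1}(\F_p)|\le X^{n-1-1/20}.
\]
So Proposition~\ref{Prop:lists} gives $\mu'(S)\le\mu'(S_1)+X^{-1/16}+X^{-\kappa}$. We repeat the
argument with $S_1$ in place of $S$. After $\ll\log m$ steps the set is empty, which proves
\eqref{eq:smallsets}.

Now fix $y\in Y$ and put $f=1_{\{y\}}-\Pi1_{\{y\}}$, so that $|f|\le1$. The determinant is an
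isomorphism from $G_M$ to $U(1)$. So $\mu_M$ and $\nu$ give the same mass to each fiber of the
determinant, and
\[
    \int f\,d\mu_M=\mu_M(y)-\nu(y).
\]
For $I\subset\{1,\dots,J\}$ put $t_I=\prod_{j\in I}t_{\Frl_j}$, and define
\[
    \varphi(g)=2^{-J}\sum_If(gt_I).
\]
The group $K'$ fixes each lattice $t_I\Lambda$, and hence each coset $t_IK$. So $\varphi$ is a function
on $Y'$. By invariance under $G_M(\A)$ we have $\int\varphi\,d\mu'=\int f\,d\mu_M$.

The inner product of $f(\,\cdot\,t_I)$ and $f(\,\cdot\,t_{I'})$ equals $\qf{T'f,f}$, where $T'$ is the
product of the $T_{\Frl_j}$ with $j\in I\setminus I'$ and the $T_{\conj\Frl_j}$ with
$j\in I'\setminus I$. By Lemma~\ref{Lem:gap}, each factor has norm at most $1/3$ on the kernel of
$\Pi$. Summing over $I$ and $I'$, we get
\[
    \|\varphi\|_2^2\le4^{-J}(2+2/3)^J=X^{-1}.
\]
So the set where $|\varphi|>X^{-1/4}$ has $\nu'$-measure at most $X^{-1/2}$. Since $|\varphi|\le1$, we
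conclude from \eqref{eq:smallsets} that
\[
    |\mu_M(y)-\nu(y)|\ll X^{-1/4}+X^{-\kappa}\log m\ll m^{-c/\log\log3m}.
\]
It remains to sum over $y$, using \eqref{eq:mass}.
\end{proof}

For a lattice $M$ of rank $k$ we define the \emph{successive minima} $m_1\le\dots\le m_k$ and primitive
sublattices $0=M_0\subset\dots\subset M_k=M$ as follows. Let $v_j$ be a shortest vector of $M$ outside
$M_{j-1}$, and put $m_j=|v_j|^2$ and $M_j=M\cap(Ev_1+\dots+Ev_j)$. By Hadamard's inequality
$d(M_j)\ll m_j^C$.

\begin{Prop}\label{Prop:general}
Let $(\Lambda,K,\Delta)$ be a lattice with level of rank $n$. Let $M\subset\Lambda$ be any primitive
sublattice with $1\le\rank M<n$, and let $m=\min M$. Then
\[
    \|\mu_M-\nu\|\ll\Delta^C\,m^{-c/\log\log3m}.
\]
\end{Prop}

\begin{proof}
We use induction on $n$. We may assume that $m$ is large and that $\Delta\le m$. Put $k=\rank M$.

\Case{I} $\log d(M)\le(\log m)^{3/2}$.

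By Proposition~\ref{Prop:balanced} we may assume $k\le n-2$. Put $B=\exp((\log m)^{7/4})$. There are
$\ll B^C$ vectors $u\in\Lambda\setminus M$ with $|u|^2\le B$. For each of them, the vectors of
$EM^\perp$ orthogonal to $u$ form a proper subspace. A box of integer points whose side exceeds the
number of these subspaces is not covered by them. Using a reduced basis of $M^\perp$, we thus find a
nonzero $e\in M^\perp$ with $|e|\ll B^C$ that is orthogonal to none of the vectors $u$.

Put $M'=\{u\in\Lambda\mid H(u,e)=0\}$ and $M''=M'\cap M^\perp$. They have corank one in $\Lambda$ and in
$M^\perp$ respectively. By the choice of $e$ we have $\min M'=m$ and $\min M''>B$. By \eqref{eq:perp},
both $\log d(M')$ and $\log d(M'')$ are $\ll\log B$. So Proposition~\ref{Prop:balanced} applies to $M'$
in $\Lambda$, and to $M''$ in the restriction to $M^\perp$. It gives
\[
    \|\mu_{M'}-\nu\|\ll\Delta^Cm^{-c/\log\log3m},\qquad
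    \|\mu_{M'}-\mu_M\|\ll(\Delta\,d(M))^CB^{-c/\log\log3B}\ll m^{-1}.
\]
The assertion follows in this case.

\Case{II} $M$ is arbitrary.

Let $j\ge1$ be the first index with $j=k$ or $\log m_{j+1}>(\log m_j)^{1+1/(4n)}$. Since
$(1+1/(4n))^n<4/3$, we have $\log d(M_j)\ll\log m_j\le(\log m)^{4/3}$. So Case I applies to $M_j$,
whose minimum is $m$. If $j=k$, which always happens for $n=2$, we are done.

If $j<k$, then $M\cap M_j^\perp$ has minimum at least $m_{j+1}$. We apply the induction hypothesis to
it in the restriction to $M_j^\perp$. The gap between $m_j$ and $m_{j+1}$ gives
\[
    \|\mu_M-\mu_{M_j}\|\ll(\Delta\,m_j)^C\,m_{j+1}^{-c/\log\log3m_{j+1}}\ll m^{-1}.
\]
This completes the proof.
\end{proof}

\section{The local-global principle for Hermitian lattices}\label{sec:Main}

Let $L$ be a lattice spanning $V$, and let $L=L_1,\dots,L_h$ represent the classes of its genus. Let
$r(M,L)$ be the number of primitive representations of $M$ by $L$, and put
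\[
    r(M,\gen L)=\Bigl(\sum_{i=1}^h\frac{r(M,L_i)}{|\Aut L_i|}\Bigr)\Big/
    \Bigl(\sum_{i=1}^h\frac1{|\Aut L_i|}\Bigr).
\]
This is the average that Siegel's formula expresses through local densities.

For $t\ge3$ put $\Theta(t)=t^{\,C_2\log\log3t}$. We choose the constant $C_2$ so large that the
following holds, by \eqref{eq:mass} and Proposition~\ref{Prop:general}, in every rank from $2$ to $n$.
\begin{enumerate}
\item[($*$)] In the situation of Proposition~\ref{Prop:general}, if $\Delta\le t^2$ and
$m\ge\Theta(t)$, then $\mu_M(y)>0$ for all $y\in Y$.
\end{enumerate}
We shall also use Witt's extension theorem and Landherr's local-global principle for Hermitian spaces
\cite[Chapters 7 and 10]{Scharlau}.

\begin{Thm}\label{Thm:main}
Let $E$ be a CM field and let $n\ge2$. There are positive constants $c$, $C$ and $C_2$, depending only
on $E$ and $n$, with the following property. Let $L$ and $M$ be totally positive definite integral
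Hermitian lattices over $E$ with $1\le\rank M<\rank L=n$, and put $m=\min M$. Suppose that $M$ is
locally primitively represented by $L$. Then $r(M,\gen L)>0$ and
\[
    \left|\frac{r(M,L)}{r(M,\gen L)}-1\right|\le C\,d(L)^C\,m^{-c/\log\log3m}.
\]
In particular, $M$ is primitively represented by $L$ if $m\ge d(L)^{C_2\log\log3d(L)}$.
\end{Thm}

\begin{proof}
By Landherr's theorem we may assume $M\subset V$. Then $M$ is a primitive sublattice of $L$ at almost
all places. At each of the other places, a primitive local representation extends to an isometry of
$V$ over the completion, by Witt's theorem. So the set $\mathcal L$ of lattices $\Lambda\in\gen L$
containing $M$ as a primitive sublattice is not empty. Hence $r(M,\gen L)>0$.

Consider the $G(F)$-orbits of pairs $(\Lambda,\sigma)$, where $\Lambda\cong L_i$ and $\sigma$ is a
primitive representation of $M$ by $\Lambda$. We weight each orbit by the inverse of the order of a
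stabilizer. Each orbit contains a pair with $\Lambda=L_i$. By Witt's theorem it also contains a pair in
which $\sigma$ is the inclusion. Counting in these two ways, we find
\[
    \frac{r(M,L_i)}{|\Aut L_i|}=
    \sum_{\substack{\Lambda\in G_M(F)\backslash\mathcal L\\ \Lambda\cong L_i}}
    \frac1{|G_M(F)\cap\Aut\Lambda|}.
\]

The set $\mathcal L$ is a finite union of $G_M(\A)$-orbits. On each of them, the weights on the right
are proportional to the invariant measure. So the probability measure that gives the class of $L_i$
the mass
\[
    \nu(L_i)\,\frac{r(M,L_i)}{r(M,\gen L)}
\]
is a convex combination of the measures $\mu_M$ attached to the triples $(\Lambda,K(\Lambda),d(L))$
with $\Lambda\in\mathcal L$. The estimate now follows from Proposition~\ref{Prop:general} and
\eqref{eq:mass}. The last assertion follows from ($*$).
\end{proof}

\begin{Thm}\label{Thm:extension}
Let $L$ and $M$ be totally positive definite integral Hermitian lattices over $E$ with
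$\rank M<\rank L=n$. Then $M$ has a primitive sublattice $N$, possibly $0$ or $M$, with
\[
    \log d(N)\ll\log d(L)\,\bigl(\log\log3d(L)\bigr)^{n-1}
\]
and with the following property. A representation of $N$ by $L$ extends to a primitive representation
of $M$ by $L$ if and only if it does so locally.
\end{Thm}

\begin{proof}
Let $k=\rank M$, and let $j\ge0$ be the first index with $j=k$ or $m_{j+1}\ge\Theta(d(L)d(M_j))$. Put
$N=M_j$. The numbers $u_i=\log(3d(L)d(M_i))$ satisfy $u_{i+1}\ll u_i\log u_i$ for $i<j$. This gives the
bound for $d(N)$. If $j=k$, there is nothing more to prove.

Let $j<k$, and take a representation of $N$ that extends locally. It is locally primitive, so we may
regard $N$ as a primitive sublattice of $L$. We apply Landherr's theorem to the orthogonal complements
of $EN$ in $EM$ and in $V$. This allows us to assume $N\subset M\subset V$. As in the previous proof,
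Witt's theorem gives $g\in G(\A)$ such that $M$ is a primitive sublattice of $\Lambda=gL$. The local
representations now fix $N$, so we may take $g\in G_N(\A)$.

Consider the restriction of $(\Lambda,K(\Lambda),d(L))$ to $N^\perp$. Its level is at most
$(d(L)d(N))^2$, and $M\cap N^\perp$ has minimum at least $m_{j+1}$. By ($*$), the class of $g^{-1}$ in
$Y_N$ has positive measure for $\mu_{M\cap N^\perp}$. So $g^{-1}\in\delta\,t\,K(\Lambda)$ for some
$\delta\in G_N(F)$ and $t\in G_M(\A)$. Then $L=\delta t\Lambda$, and $M$ is a primitive sublattice of
$t\Lambda$. Therefore $\delta|_M$ is a primitive representation of $M$ by $L$ that fixes $N$. The
converse is clear.
\end{proof}

\begin{Rmk}
For a given $L$, Theorem~\ref{Thm:extension} involves only finitely many isometry classes $N$, and each
has finitely many representations by $L$. Apart from these data, the question whether $L$ primitively
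represents a lattice of smaller rank is purely local. A lattice $M$ is represented by $L$ exactly when
one of its finitely many integral overlattices in $EM$ is primitively represented. So the theorem also
gives a criterion for representations that need not be primitive.
\end{Rmk}

\begin{Rmk}
In Theorem~\ref{Thm:main} the minimum cannot be replaced by the discriminant, and primitivity cannot be
dropped. Let $E=\Q(\sqrt{-7})$ and $\alpha=(1+\sqrt{-7})/2$. Consider the well-known lattice of the
Klein quartic,
\[
    L=\{(x,y,z)\in\Fro^3\mid x\equiv y\equiv z\ (\mathrm{mod}\ \alpha),\
    x+y+z\equiv0\ (\mathrm{mod}\ \conj\alpha)\},
\]
with the form $\frac12(x\conj x+y\conj y+z\conj z)$. It is in the genus of $\qf{1,1,1}$ and does not
represent $1$. Let $q$ be a prime inert in $E$. Since $\qf{1,1}$ is universal \cite{EK1}, we can write
$q=\xi\conj\xi+\zeta\conj\zeta$. So $\qf{1,q}$ is primitively represented by $\qf{1,1,1}$, but it is
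not represented by $L$.

The vectors $(\xi,\zeta,0)$ and $(-\conj\zeta,\conj\xi,0)$ show that $\qf{1,1,1}$ also represents
$\qf{q,q}$, whose minimum tends to infinity with $q$. A copy of $\qf{q,q}$ in $L$ could not be
primitive, because $L/qL$ has no totally isotropic plane. Its saturation would then be unimodular, and
$L$ would split off $\qf1$. So $\qf{q,q}$ is represented by $L$ locally but not globally.
\end{Rmk}

\begin{Rmk}
We do not obtain a power saving. The factor $\log\log3m$ arises in Proposition~\ref{Prop:balanced},
where we average over the divisors of an ideal of norm at most a small power of $m$. The number of
such divisors is at most $m^{C/\log\log m}$. In codimension at least two, a power saving should follow
from \cite{ELMW}. In codimension one with $n\ge3$, we leave it as an open problem.
\end{Rmk}

\end{document}
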